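\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amssymb,amsmath}

\newcommand{\co}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cA}{{\cal A}}
\newcommand{\E}{{\mathbf E}\,}
\newcommand{\Prob}{{\mathbf P}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\renewcommand{\thesection}{\Roman{section}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Mortality is the only obstruction to computing\\ the Lyapunov exponent of matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
No algorithm approximates the largest Lyapunov exponent of all finite families of integer matrices, because it is undecidable whether some product of the matrices vanishes. We prove that this is the only obstacle. If a family of $d\times d$ matrices with algebraic entries is irreducible and has no zero product, then the standard upper bound obtained from products of length $k$ exceeds the Lyapunov exponent by at most $Ck^{-\alpha}$. Here $\alpha>0$ depends only on $d$, and $C$ can be computed from the input. The matrices may be singular and may have entries of any sign. For an arbitrary algebraic family, the answers to at most $d$ questions about zero products suffice to compute the exponent to every accuracy. In particular, a finite exponent is always a computable number. We show that this is false for $2\times2$ matrices with computable real entries.
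\end{abstract}

\section{Introduction}

Fix a finite family $\cA=\{A_1,\ldots,A_m\}$ of $d\times d$ matrices and positive probabilities $p_1,\ldots,p_m$, the smallest of which is denoted by $p$. Let $X_k$ be the product of $k$ matrices drawn independently from $\cA$ with these probabilities. Furstenberg and Kesten~\cite{FK} proved that $\frac1k\log\|X_k\|$ tends almost surely to a constant $\lambda\in[-\infty,\infty)$, the (largest) {\em Lyapunov exponent}, and that
\begin{equation}\label{LE}
\lambda\ =\ \lim_{k\to\infty}\lambda_k\ =\ \inf_k\lambda_k\,,\qquad\text{where}\quad \lambda_k\ =\ \frac1k\,\E\log\|X_k\|\,.
\end{equation}
We use the spectral norm. By~(\ref{LE}), it is easy to approach $\lambda$ from above. To compute it, one needs lower bounds that converge to it.

Two negative results stand in the way. A family is called {\em mortal} if some product of its matrices is zero, and {\em immortal} otherwise. Mortality of integer matrices is undecidable~\cite{Pat}, even for $d=2$~\cite{QSDL}, and Tsitsiklis and Blondel~\cite{TB} used mortality to show that no algorithm approximates $\lambda$. Protasov and Jungers~\cite[Theorem~4]{PJ} showed that lower bounds depending continuously on the matrices cannot converge to $\lambda$ for all irreducible families. Both arguments rely on zero products. Is there any other reason why $\lambda$ should be impossible to compute?

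We prove that for algebraic entries there is none. Let, for instance, $\cA$ be an immortal family of integer matrices with no common nontrivial invariant subspace in $\Q^d$, and let the entries be at most $e^L$ in modulus, $L\ge1$. Then
\begin{equation}\label{main}
\lambda_k\ -\ C\,p^{-C}\,L\,k^{-\alpha}\quad\le\quad\lambda\quad\le\quad\lambda_k\qquad\text{for all }k\ge1,
\end{equation}
where $\alpha=2^{-8d^3}$ and $C$ is a computable function of $d$. An arbitrary algebraic family splits into at most $d$ irreducible blocks, and it is enough to know which of them are mortal.

Section~\ref{s2} collects three elementary lemmas. In Section~\ref{s3} we show that a long random product in an irreducible group behaves like a generic element of a certain subspace. Section~\ref{s4} applies this to singular matrices and proves the bound~(\ref{main}) (Theorems~\ref{th1} and~\ref{th2}). The algorithm and its consequences are in Section~\ref{s5} (Theorem~\ref{th3}). Section~\ref{s6} shows that the assumptions are needed. In particular, Theorem~\ref{th4} gives an irreducible immortal pair of computable real matrices whose exponent is not computable.

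The calculation of $\lambda$ is a long-standing problem, singled out by Kingman~\cite{King}. Most rigorous methods use positivity~\cite{Key,Pol,PJ}. In particular, Protasov and Jungers~\cite{PJ} obtained convergent two-sided bounds for nonnegative matrices without zero rows and columns. For invertible matrices there is a developed theory of stability of $\lambda$; see~\cite{FKi,AEV,Bar}. Less is known when the matrices are singular and have mixed signs. Freijo and Duarte~\cite{FD} treated cocycles of constant rank by reducing them to invertible ones. Duarte, Dur\~aes, Graxinha and Klein~\cite{DDGK} described the discontinuities of $\lambda$ for $d=2$. Duarte and Graxinha~\cite{DG} proved H\"older continuity under gap and moment assumptions. P\'eneau~\cite{Pen} proved exponential convergence of directions for immortal, strongly irreducible, proximal families. As far as we know, it was open even whether the exponent of every fixed immortal family of integer matrices is a computable number.

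The bound~(\ref{main}) differs from these results in three respects.
1)~It needs no invariant cone, invertibility, constant rank, strong irreducibility or spectral gap.
2)~Its constants are read off from the size of the input. They do not involve the minimal rank of a product, which cannot be computed in general.
3)~For fixed $d$ it gives a randomized algorithm whose running time is polynomial in the input length, in $1/p$ and in the inverse accuracy.
The constants are far too large for numerical work. The results concern what can be computed in principle.

The main difficulty is that the rank of $X_k$ may keep one value for an extremely long time and then fall. A finite computation may therefore never see the regime that determines $\lambda$. We show that such late events cost little. On every time scale, a long product consists of invertible products of a smaller size, interrupted by a few exceptional segments. Its norm is then controlled by a multilinear map of small arithmetic complexity. Immortality says that this map is not zero, and Liouville's inequality says that it is then not small.

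Several ingredients have antecedents. Compression to the image of a product of given rank is standard for matrix semigroups and is used in~\cite{FD,HOPW}. Finite unions of subspaces containing a semigroup are studied in~\cite{BS}. Lemma~\ref{escape} is a Littlewood--Offord estimate of the kind found in~\cite{TV,BB}, and we prove it by Nash's method. Passing from exact to approximate non-concentration by means of heights is familiar from the work of Bourgain and Gamburd~\cite{BG}.

\section{Matrices with algebraic entries: three lemmas}\label{s2}

Throughout, $K\subset\co$ is a number field of degree at most $D$. The letter $C$ denotes positive constants that depend only on $d$ and $D$ and can be computed from them. Its value may change from line to line. The word ``bounded'' means bounded by such a constant.

The {\em height} $\hgt(A)$ of a matrix $A$ over $K$ is $1$ plus the absolute logarithmic Weil height of the projective point whose coordinates are $1$ and the entries of $A$. For an integer matrix it equals $1+\log\max(1,\max|a_{ij}|)$. We use the following standard facts for matrices of bounded size~\cite[Chapter~1]{BoG}.

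\smallskip
(H1) $\hgt(B_1\cdots B_n)\le C\sum_i\hgt(B_i)$ for every $n$.

(H2) A matrix obtained from the entries of boundedly many matrices of height at most $h$ by boundedly many arithmetic operations has height at most $Ch$. The eigenvalues of a matrix of height $h$ also have height at most $Ch$.

(H3) (Liouville's inequality) If $A\ne0$, then $\bigl|\log\|A\|\bigr|\le C\hgt(A)$.
\smallskip

We write $M_r$ for the space of complex $r\times r$ matrices. If $\phi$ is a linear map from $M_r$ to a normed space and $V\subset M_r$ is a subspace, then $\|\phi\|_V$ is the norm of the restriction of $\phi$ to $V$.

\begin{lemma}\label{basis}
Let $r\le d$, and let $V\subset M_r$ have a basis $a_1,\ldots,a_f$ of matrices over $K$ of height at most $h$. Then $\max_i\|\phi(a_i)\|\ge e^{-Ch}\|\phi\|_V$ for every $\phi$.
\end{lemma}
\begin{proof}
By Cramer's rule, (H2) and (H3), an element of $V$ of norm $1$ has coordinates of modulus at most $e^{Ch}$ in this basis.
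\end{proof}

\begin{lemma}\label{orbit}
There is a computable number $N=N(d,D)$ with the following property. If $n\le d^2$ and a subspace of $K^n$ has a finite orbit under a subgroup of $GL_n(K)$, then this orbit has at most $N$ elements.
\end{lemma}
\begin{proof}
Passing to an exterior power, we may assume that a group $H$ permutes transitively finitely many lines, which span a $K$-space $W$ of bounded dimension. The subgroup $H_1$ fixing all these lines is normal and has finite index. The space $W$ is the direct sum of common eigenspaces of $H_1$. They are permuted by $H$, and each of our lines lies in one of them.

The stabilizer of such an eigenspace $W'$ is transitive on the lines that lie in $W'$. Its image in $PGL(W')$ is finite, since $H_1$ acts on $W'$ by scalars. Acting by conjugation on ${\rm End}_K W'$, this image embeds in $GL_a(\Q)$ with $a\le D(\dim W)^2$. By Minkowski's theorem, a finite subgroup of $GL_a(\Q)$ has order at most $3^{a^2}$. So there are at most $3^{a^2}$ lines in each eigenspace.
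\end{proof}

We fix this $N$ and put $\ell=d^{\,2(N+d)}$. The identity matrix $I$ counts as a product of length $0$.

\begin{lemma}\label{short}
If a homogeneous polynomial on $M_d$ of degree at most $N+d$ vanishes on all products of at most $\ell$ matrices from $\cA$, then it vanishes on all products.
\end{lemma}
\begin{proof}
A homogeneous polynomial of degree $s$ in $B$ is a linear form in $B^{\otimes s}$. Consider the span of the matrices $B^{\otimes s}$ over products $B$ of length at most $j$. These spans increase with $j$, and they are constant from the first repetition on. Their dimensions do not exceed $d^{2s}\le\ell$.
\end{proof}

\section{Random products in an irreducible group}\label{s3}

In this section $1\le r\le d$, and $\Gamma\subset GL_r(K)$ is a group acting irreducibly on $\co^r$. Let $G$ be its Zariski closure in $GL_r(\co)$, and let $G^0$ be the identity component of $G$. Recall that $G^0$ is normal and has finite index. Its cosets are irreducible varieties, so a coset contained in a finite union of subspaces is contained in one of them.

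Let $V_0\subset M_r$ be the linear span of $G^0$. It is an algebra, and it is spanned by the dense subset $\Gamma\cap G^0$ of $G^0$. For $\gamma\in\Gamma$ we call the subspace
$$
V(\gamma)\ =\ \gamma V_0\ =\ V_0\gamma
$$
the {\em cell} of $\gamma$. All cells have the same dimension, and every element of $\Gamma$ lies in exactly one of them. The rule $V(\gamma)V(\gamma')=V(\gamma\gamma')$ makes the cells a finite group. By Lemma~\ref{orbit}, there are at most $N$ cells.

\begin{definition}
A set $\Sigma\subset\Gamma$ is rich if every union of at most $N$ subspaces of $M_r$ that contains $\Sigma$ also contains $\Gamma$. A random element of $\Gamma$ with finitely many values is $(h,c)$-admissible if all its values have height at most $h$, and the values taken with probability at least $c$ form a rich set.
\end{definition}

\begin{lemma}\label{rich}
Let $\Sigma$ be rich.

{\rm(i)} Every cell $V$ is spanned by $\Sigma\cap V$.

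{\rm(ii)} Let $F\subset M_r$ be a subspace defined over $K$ with $V_0F\ne F$. Then $F$ has an infinite orbit under left multiplication by the group generated by the elements $\sigma'\sigma^{-1}$, $\sigma,\sigma'\in\Sigma$.
\end{lemma}
\begin{proof}
(i) The union of ${\rm span}(\Sigma\cap V)$ and the other cells contains $\Sigma$, and hence contains $G$. A coset of $G^0$ spanning $V$ lies in one of these subspaces. This can only be the first one.

(ii) Suppose the orbit is finite. By Lemma~\ref{orbit} it has at most $N$ elements $F'$. Fix $\sigma\in\Sigma$. Then $\Sigma$, and hence $G$, lies in the union of the subspaces $\{x:\ x\sigma^{-1}F\subset F'\}$. So $V_0\sigma^{-1}F\subset F'$ for one $F'$. Since $V_0\sigma^{-1}=\sigma^{-1}V_0$, we get $\dim V_0F\le\dim F$, and hence $V_0F=F$.
\end{proof}

\subsection{Escape from subspaces}

Put $\theta=2^{-d^2}$. The factors below need not be identically distributed.

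\begin{lemma}\label{escape}
Let $g$ be a product of $t$ independent $(h,c)$-admissible elements. If $F$ is a proper subspace of a cell, then $\Prob(g\in F)\le C(c^2t)^{-\theta}$.
\end{lemma}
\begin{proof}
We may assume that $F$ meets $\Gamma$ and is spanned by $F\cap\Gamma$. Then $F$ is defined over $K$. Moreover, $V_0F$ contains a whole cell, so $V_0F\ne F$. The same holds for all subspaces $\gamma F$, $\gamma\in\Gamma$.

We first show that the translates of $F$ spread out. Apply to $F$, one after another, the inverses of independent admissible elements. Let $f_i$ be the distribution of the resulting subspace after $i$ steps, and let $u_i=\sum_{F'}f_i(F')^2$. Let $\gamma$ be the next element, $\tilde\gamma$ an independent copy of it, and $\Sigma$ its rich set. Since $f_{i+1}(F')=\E f_i(\gamma F')$, we have
$$
u_i-u_{i+1}=\frac12\,\E\sum_{F'}\bigl(f_i(\gamma F')-f_i(\tilde\gamma F')\bigr)^2\ \ge\ \frac{c^2}2\sum_{\sigma,\sigma'\in\Sigma}\sum_{F'}\bigl(f_i(F')-f_i(\sigma'\sigma^{-1}F')\bigr)^2 .
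$$
Join every $F'$ to the subspaces $\sigma'\sigma^{-1}F'$. By Lemma~\ref{rich}(ii), all components of this graph are infinite. Let $\mu=\max f_i$, so that $\mu\ge u_i$. Fewer than $2/\mu$ vertices have $f_i>\mu/2$. Hence a simple path with at most $2/\mu$ edges leads from a maximum point to a vertex with $f_i\le\mu/2$. By the Cauchy--Schwarz inequality, this path contributes at least $\mu^3/8$ to the last double sum. Thus $u_{i+1}\le u_i-c^2u_i^3/16$, which gives $u_{i+1}^{-2}\ge u_i^{-2}+c^2/8$.

We may assume $t\ge d^2$. Put $\tau=\lfloor t/d^2\rfloor$ and $u=\min\{1,(8/(c^2\tau))^{1/2}\}$. If $g'$ and $\tilde g'$ are independent copies of a product of $\tau$ independent admissible elements, we have proved that
\begin{equation}\label{collide}
\Prob\bigl(g'^{-1}F=\tilde g'^{-1}F\bigr)\ \le\ u .
\end{equation}

Let $\beta_j$ be the supremum of $\Prob(g\in F)$ over all proper subspaces $F$ of cells with $\dim F\le j$, and over all products $g$ of at least $j\tau$ independent $(h,c)$-admissible elements. Clearly, $\beta_0=0$. Write $g=g'g''$, where $g'$ has $\tau$ factors. By the Cauchy--Schwarz inequality in the variable $g''$ and by~(\ref{collide}),
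$$
\Prob(g\in F)^2\ \le\ \Prob\bigl(g''\in g'^{-1}F\cap\tilde g'^{-1}F\bigr)\ \le\ u+\beta_{j-1}\,,
$$
because two distinct translates of $F$ meet in a subspace of smaller dimension. By induction, $\beta_j\le2u^{2^{-j}}$. It remains to take $j=d^2-1$.
\end{proof}

\begin{lemma}\label{generic}
Let $g$ be as in Lemma~\ref{escape}, and let $\phi$ be a linear map from $M_r$ to a normed space. With probability at least $1-C(c^2t)^{-\theta}$,
$$
\|\phi(g)\|\ \ge\ e^{-Cht}\,\|\phi\|_{V(g)}\,.
$$
\end{lemma}
\begin{proof}
All values of $g$ have height at most $Cht$. By Lemma~\ref{basis}, the values in a given cell that violate the inequality contain no basis of that cell. So they span a proper subspace. Apply Lemma~\ref{escape} to each of the at most $N$ cells.
\end{proof}

\subsection{Two inequalities for cells}

Clifford's theorem says that the restriction of an irreducible representation to a normal subgroup is completely reducible, and that the whole group permutes the isotypic components transitively. Let $\pi_1,\pi_2,\ldots$ be the projections onto the isotypic components of $G^0$ in $\co^r$. There are at most $r$ of them. They are central in $V_0$, their sum is $I$, and each $V_0\pi_j$ is isomorphic to a full matrix algebra. The group $\Gamma$ permutes them transitively by conjugation. The permutation defined by $\gamma$ depends only on the cell $V(\gamma)$.

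\begin{lemma}\label{algebra}
Suppose there is a rich set $\Sigma$ whose elements have height at most $h$. Let $x,y,z\in\Gamma$.

{\rm(i)} $1\le\|\pi_j\|\le e^{Ch}$.

{\rm(ii)} If $\pi_{j'}=(zx)\pi_j(zx)^{-1}$, then
$$
\sup\bigl\{\|yax\pi_j\|:\ a\in V(z),\ \|a\|\le1\bigr\}\ \ge\ e^{-Ch}\,\|y\pi_{j'}\|\,\|x\pi_j\|\,.
$$

{\rm(iii)} For all cells $V',V''$ and every linear map $\phi$,
$$
\sup\|\phi(a'xa'')\|\ \ge\ e^{-Ch}\,\|\phi\|_{V'V(x)V''}\,\min_j\|x\pi_j\|\,,
$$
where $a'$ and $a''$ run over the unit balls of $V'$ and $V''$.
\end{lemma}
\begin{proof}
Note that $\|\sigma^{\pm1}\|\le e^{Ch}$ for $\sigma\in\Sigma$. Choose a basis $\{b_i\}$ of $V_0$ in $\Sigma$. The form $\tr(ab)$ is nondegenerate on $V_0$. Let $\{b_i^*\}$ be the dual basis. By (H2) and (H3), $\|b_i^*\|\le e^{Ch}$. Every $w\in V_0$ satisfies
\begin{equation}\label{dual}
w\ =\ \sum_i\tr(wb_i)\,b_i^*\,.
\end{equation}
The number $\tr(\pi_jb_i)$ is a sum of at most $r$ eigenvalues of $b_i$. So~(\ref{dual}) with $w=\pi_j$ proves~(i).

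Let $m_j\le r$ be the multiplicity of the irreducible $G^0$-module in the range of $\pi_j$. Then
\begin{equation}\label{casimir}
\sum_i b_i\,w\,b_i^*\ =\ m_j^{-2}\,\tr(w)\,\pi_j\,,\qquad w\in V_0\pi_j\,.
\end{equation}
Indeed, the left side does not depend on the basis, and for a basis of matrix units the identity is immediate.

Take $\sigma\in\Sigma\cap V(x)$. By~(\ref{dual}), some basis element $b$ satisfies $|\tr(\sigma^{-1}x\pi_jb)|\ge e^{-Ch}\|x\pi_j\|$. Substituting $w=\sigma^{-1}x\pi_jb$ in~(\ref{casimir}), we obtain
\begin{equation}\label{unit}
\pi_j=\sum_i u_i\,x\pi_j\,v_i\,,\qquad u_i\in V(x^{-1}),\quad v_i\in V_0,\quad \sum_i\|u_i\|\,\|v_i\|\le\frac{e^{Ch}}{\|x\pi_j\|}\,.
\end{equation}

For (ii), take $\sigma'\in\Sigma\cap V(zx)$. Then $y\pi_{j'}\sigma'=y\sigma'\pi_j=\sum_i y(\sigma'u_i)x\pi_jv_i$, and $\sigma'u_i\in V(z)$. Taking norms gives~(ii).

For (iii), sum~(\ref{unit}) over $j$ and absorb $\pi_j$ into $v_i$. This gives $I=\sum u_ixv_i$ with $\sum\|u_i\|\|v_i\|\le e^{Ch}/\min_j\|x\pi_j\|$. Take $\sigma''\in\Sigma\cap V''$. Every $w\in V'V(x)V''$ equals $\sum(w\sigma''^{-1}u_i)\,x\,(v_i\sigma'')$, where the left factors lie in $V'$ and the right factors lie in $V''$. Apply $\phi$ and take norms.
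\end{proof}

\subsection{The size of a long product}

In Lemma~\ref{generic} the loss is linear in the number of factors. We now make it sublinear and bring in the norm of the product. Put $\kappa=8/\theta=2^{d^2+3}$.

\begin{proposition}\label{key}
Let $R\ge\max\{2,1/c\}$ be an integer, and let $g$ be a product of $q\ge R^\kappa$ independent $(h,c)$-admissible elements. For every linear map $\phi$ from $M_r$ to a normed space, with probability at least $1-C/R$,
$$
\|\phi(g)\|\ \ge\ e^{-Chq/R}\ \|g\|\ \|\phi\|_{V(g)}\,.
$$
\end{proposition}
\begin{proof}
Put $S=R^3$ and $t=R^{2+4/\theta}$. Then $St\le q/R$ and $(S+2)t\le q$. For products of $t$ factors, Lemma~\ref{generic} fails with probability at most $CR^{-4}$. Split the product as
$$
g=z'xz'',\qquad x=y_Sz_S\cdots y_1z_1\,,
$$
where $z',z''$ and all the $z_\nu$ have $t$ factors, and each $y_\nu$ has at most $q/S$ factors. We claim that, with probability at least $1-C/R$,
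\begin{equation}\label{balance}
\min_j\|x\pi_j\|\ \ge\ e^{-Chq/R}\,\|x\|\,.
\end{equation}

Fix $j$. Put $x_0=I$ and $x_\nu=y_\nu z_\nu x_{\nu-1}$, and define $j_\nu$ by
$\pi_{j_\nu}=(z_\nu x_{\nu-1})\pi_j(z_\nu x_{\nu-1})^{-1}$.
Then $x_\nu\pi_j=y_\nu\pi_{j_\nu}z_\nu x_{\nu-1}\pi_j$, so
$$
\|x_\nu\pi_j\|\ \le\ e^{Cht}\,\|y_\nu\pi_{j_\nu}\|\,\|x_{\nu-1}\pi_j\|\,.
$$
For the opposite inequality, condition on $y_\nu$ and $x_{\nu-1}$. Apply Lemma~\ref{generic} to $z_\nu$ and the map $a\mapsto y_\nu ax_{\nu-1}\pi_j$, and then use Lemma~\ref{algebra}(ii). With probability at least $1-CR^{-4}$ we get
$$
\|x_\nu\pi_j\|\ \ge\ e^{-Cht}\,\|y_\nu\pi_{j_\nu}\|\,\|x_{\nu-1}\pi_j\|\,.
$$
Hence, with probability at least $1-C/R$, the number $\log\|x\pi_j\|$ differs by at most $ChSt\le Chq/R$ from
$$
\Lambda_j\ =\ \sum_{\nu=1}^S\log\|y_\nu\pi_{j_\nu}\|\,.
$$

The sum $\Lambda_j$ is a function of the $y_\nu$ and of the cells $V(z_\nu)$. By Lemma~\ref{rich}(i), every factor falls in every cell with probability at least $c$. So the law of $V(z_\nu)$ is within $(1-c)^t\le R^{-4}$ of the uniform law on the group of cells, in total variation. At the cost of an error $1/R$ in probability, we may therefore treat these cells as uniform, independent of each other and of the $y_\nu$.

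By transitivity, $j_1,\ldots,j_S$ are then uniform, independent of each other and of the $y_\nu$. Thus $\Lambda_j$ is a sum of $S$ independent terms, and its law does not depend on $j$. Each term is at most $Chq/S$ in modulus, by Lemma~\ref{algebra}(i) and the bound $\|y_\nu^{\pm1}\|\le e^{Chq/S}$. By Chebyshev's inequality, $\Lambda_j$ is within $Chq/R$ of its mean with probability at least $1-R^2/S=1-1/R$.

So, with probability at least $1-C/R$, all the numbers $\log\|x\pi_j\|$ are within $Chq/R$ of the same constant. Since $\|x\|\le\sum_j\|x\pi_j\|$, this proves~(\ref{balance}).

Finally, we apply Lemma~\ref{generic} twice, each time conditioning on the other factors. We apply it to $z'$ with the map $a\mapsto\phi(axz'')$. We apply it to $z''$ with the map that sends $a$ to the operator $a'\mapsto\phi(a'xa)$ on $V(z')$. With probability at least $1-CR^{-4}$, this gives
$$
\|\phi(g)\|\ \ge\ e^{-Cht}\sup\|\phi(a'xa'')\|\,,
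$$
where $a'$ and $a''$ run over the unit balls of $V(z')$ and $V(z'')$. The proposition now follows from Lemma~\ref{algebra}(iii), from~(\ref{balance}), and from $\|g\|\le e^{Cht}\|x\|$.
\end{proof}

\section{The Lyapunov exponent of singular matrices}\label{s4}

From now on, the matrices of $\cA$ have entries in $K$ and heights at most $L$. By (H1) and (H3), every nonzero product $B$ of length $k$ satisfies
\begin{equation}\label{apriori}
\bigl|\log\|B\|\bigr|\ \le\ CLk\,.
\end{equation}
In particular, $|\lambda|\le CL$ for every immortal family.

\subsection{Two conditions}

We start with families that satisfy the following conditions.

\smallskip
{\bf(a)} The matrices have no common nontrivial invariant subspace in $\co^d$.

{\bf(b)} The family is immortal.
\smallskip

\noindent By Burnside's theorem, {\bf(a)} means that the products span $M_d$. By Lemma~\ref{short}, the products of length at most $\ell$ already do.

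\begin{theorem}\label{th1}
If $\cA$ satisfies {\bf(a)} and {\bf(b)}, then for every $k\ge1$
$$
0\ \le\ \lambda_k-\lambda\ \le\ C\,p^{-C}L\,k^{-\alpha_0},\qquad \alpha_0=2^{-d(d^2+5)} .
$$
\end{theorem}
\begin{proof}
{\em Step 1. Reductions.} The sequence $b_k=k(\lambda_k-\lambda)$, with $b_0=0$, is nonnegative and subadditive. Add $I$ to the family with probability $1/2$, and halve the other probabilities. The new family has exponent $\lambda/2$. Its sequence is $b'_k=\E b_J$, where $J$ is binomial with parameters $k$ and $1/2$. Since $b_k\le b_J+b_{k-J}$, we have $b_k\le2b_k'$.

We may thus assume that $I\in\cA$ and $p\le1/2$. Put $c=p^\ell$. Every product of length at most $\ell$ is then a value of $X_\ell$ with probability at least $c$.

We shall prove the following, for a sufficiently large constant $C_0\ge4$ depending only on $d$ and $D$. If $n$ and $Q$ are powers of two with $Q\ge C_0/c$ and $n\ge Q^{1/\alpha_0}$, then
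\begin{equation}\label{dyadic}
\lambda_{n/2}-\lambda_n\ \le\ CL/Q\,.
\end{equation}
This implies the theorem. Indeed, for any power of two $n\ge2$, let $Q$ be the largest power of two not exceeding $n^{\alpha_0}$. Use~(\ref{dyadic}) if $Q\ge C_0/c$, and~(\ref{apriori}) otherwise. In both cases $\lambda_{n/2}-\lambda_n\le CLc^{-1}n^{-\alpha_0}$. Summing over $n=2k,4k,\ldots$, we get $b_k\le CLc^{-1}k^{1-\alpha_0}$ when $k$ is a power of two. The general case follows from the binary expansion of $k$ and subadditivity.

\smallskip
{\em Step 2. A range of lengths on which the rank is stable.} For $i=0,\ldots,d$ put
$$
m_i=Q^{(4\kappa)^{d-i}},\qquad t_i=n/m_i\,.
$$
Since $(4\kappa)^d=1/\alpha_0$, the numbers $t_0<\cdots<t_d$ are integer powers of two. Let $r_i$ be the least $j$ such that $\Prob(\rank X_{t_i}\le j)\ge1/Q$. The sequence $r_0,\ldots,r_d$ is nonincreasing. By {\bf(b)}, it takes values in $\{1,\ldots,d\}$. Hence $r_i=r_{i+1}$ for some $i$. Denote this value by $r$, and put
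$$
M=m_{i+1},\qquad T=t_{i+1}=n/M,\qquad s=Q^2t_i,\qquad q=\frac{T}{4s}\,.
$$
Then $M\ge Q$ and $s\ge\ell$. The number $q=M^{4\kappa-1}/(4Q^2)$ is an integer, and
$$
M^{2\kappa}\ \le\ q\ \le\ Q^{1/\alpha_0}.
$$

The rank of a product is at most the rank of each of its pieces. Cutting $X_s$ into $Q^2$ independent pieces gives
$$
\Prob(\rank X_s>r)\ \le\ (1-1/Q)^{Q^2}\ \le\ e^{-Q}.
$$
Next, $X_T$ contains at least $q/3$ disjoint pieces of length $9s$. If $u=\Prob(\rank X_{9s}<r)$, then
$$
1-1/Q\ \le\ \Prob(\rank X_T\ge r)\ \le\ e^{-uq/3},
$$
so $u\le6/(qQ)$. Since $qQe^{-Q}\le C$, we conclude that
\begin{equation}\label{stable}
\Prob(\rank X_t\ne r)\ \le\ \frac{C}{qQ}\qquad\text{for}\quad s\le t\le9s .
\end{equation}

\smallskip
{\em Step 3. Regular segments.} A {\em segment} is a string of $T=4qs$ consecutive factors. We cut its product in a fixed way as
$$
Y\ =\ Z_qB_qZ_{q-1}\cdots Z_1B_1Z_0\,,
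$$
where each $B_i$ has $\ell$ factors and each $Z_i$ has between $s$ and $4s$ factors. Let $P$ be an independent random product of length $s$. Call the segment {\em regular} if all the matrices
$$
P,\qquad Z_i,\qquad PZ_i,\qquad Z_iP,\qquad Z_iB_iZ_{i-1}
$$
have rank $r$. By~(\ref{stable}), it is irregular with probability at most $C/Q$. We choose $C_0$ so that this bound is less than $c$. We then fix, for the rest of the proof, a value of $P$ for which the conditional probability of irregularity obeys the same bound. In particular, $\rank P=r$.

Write $P=UW$, where $U$ consists of $r$ independent columns of $P$. By (H1) and (H2), the matrices $U$ and $W$ have height at most $CLs$. For $A\in M_d$ put $[A]=WAU\in M_r$. Then
\begin{equation}\label{bracket}
[APA']\ =\ [A]\,[A']\,.
\end{equation}
So the invertible matrices $[B]$, where $B$ runs over all products of matrices from $\cA$, form a semigroup $\Gamma^+$. Let $\Gamma\subset GL_r(K)$ be the group it generates. A nonempty Zariski closed subsemigroup of $GL_r(\co)$ is a group, so $\Gamma^+$ is Zariski dense in $\Gamma$.

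Suppose that $Z$, $PZ$ and $ZP$ have rank $r$, and let $Z=U'W'$ be a factorization of full rank. Then $WU'$ and $W'U$ are invertible. Hence $[Z]$ is invertible and $Z=ZU[Z]^{-1}WZ$. If this holds for $Z_i$ and $Z_{i-1}$, then $Z_iB_iZ_{i-1}$ has rank $r$ exactly when $[Z_iB_iZ_{i-1}]$ is invertible. Consequently, for a regular segment,
\begin{equation}\label{factor}
Y=(Z_qU)\ g_q\cdots g_1\ \bigl([Z_0]^{-1}WZ_0\bigr),\qquad g_i=[Z_i]^{-1}[Z_iB_iZ_{i-1}]\in\Gamma\,.
\end{equation}
The $g_i$ and the two outer factors have height at most $h=CLs$.

\smallskip
{\em Step 4. The assumptions of Proposition~\ref{key} hold.} First, $\Gamma$ is irreducible. Indeed, for some values of $Z_0,\ldots,Z_q$ the conditional probability of irregularity is less than $c$. For these values, $[Z_1BZ_0]$ is invertible, and so lies in $\Gamma$, for every product $B$ of length at most $\ell$. Such products span $M_d$, and the map $A\mapsto[Z_1AZ_0]$ is onto $M_r$. So $\Gamma$ spans $M_r$.

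Now condition on the event that the segment is regular and on any values of $Z_0,\ldots,Z_q$ compatible with it. The remaining condition is that each $g_i$ is invertible, and it concerns each $B_i$ separately. So $g_1,\ldots,g_q$ are independent. We show that they are $(h,c)$-admissible.

Put $g(A)=[Z_i]^{-1}[Z_iAZ_{i-1}]$. Let $\Sigma$ be the set of invertible matrices $g(B)$, where $B$ is a product of length at most $\ell$. Each of them is a value of $g_i$ with conditional probability at least $c$. To prove that $\Sigma$ is rich, let $f$ be a product of at most $N$ linear forms, and suppose $f$ vanishes on $\Sigma$. The homogeneous polynomial
$$
A\ \mapsto\ f(g(A))\,\det g(A)
$$
vanishes on all products of length at most $\ell$. By Lemma~\ref{short}, it vanishes on all products. By~(\ref{bracket}), we have $g(PBP)=[B][Z_{i-1}]$. Hence $f$ vanishes on $\Gamma^+[Z_{i-1}]$, and therefore on $\Gamma$. A union of at most $N$ subspaces is the common zero set of polynomials $f$ of this form. So $\Sigma$ is rich.

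\smallskip
{\em Step 5. Putting the segments together.} Write $X_n=Y_M\cdots Y_1$ as a product of $M$ segments, and put
$$
\Delta\ =\ \sum_{b=1}^M\log\|Y_b\|\ -\ \log\|X_n\|\,.
$$
By {\bf(b)} and~(\ref{apriori}), we always have $0\le\Delta\le CLn$. Let $\nu$ be the number of irregular segments, so that $\E\nu\le CM/Q$. Condition on the positions and the contents of the irregular segments, and on all the $Z_i$ in the $w=M-\nu$ regular ones. By~(\ref{factor}),
$$
X_n\ =\ \Phi\bigl(g^{(1)},\ldots,g^{(w)}\bigr),
$$
where $\Phi$ is now a fixed multilinear map on $(M_r)^w$. The $g^{(b)}$ are independent, and each is a product of $q$ independent admissible elements.

Put $V_b=V(g^{(b)})$. For $0\le b\le w$, let $\Phi_b$ be the norm of the multilinear map
$$
(a_{b+1},\ldots,a_w)\ \mapsto\ \Phi\bigl(g^{(1)},\ldots,g^{(b)},a_{b+1},\ldots,a_w\bigr)\quad\text{on}\quad V_{b+1}\times\cdots\times V_w\,.
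$$
Thus $\Phi_w=\|X_n\|$. Condition on all the products except $g^{(b)}$, and let $\phi(a)$ be the same multilinear map with $a$ in place of $g^{(b)}$. Then $\|\phi(g^{(b)})\|=\Phi_b$ and $\|\phi\|_{V_b}=\Phi_{b-1}$. We apply Proposition~\ref{key} with $R=M^2$ for each $b$. With probability at least $1-CM/R\ge1-C/Q$, we obtain
\begin{equation}\label{chain}
\log\|X_n\|\ \ge\ \log\Phi_0\ +\ \sum_{b=1}^w\log\|g^{(b)}\|\ -\ CMhq/R\,.
\end{equation}

It remains to bound $\Phi_0$ from below, and here immortality is essential. Since $X_n\ne0$, the map $\Phi$ is not zero on $V_1\times\cdots\times V_w$. By Lemma~\ref{rich}(i), every cell has a basis of elements of height at most $h$. Hence $\Phi(\sigma_1,\ldots,\sigma_w)\ne0$ for some such elements $\sigma_b\in V_b$. This matrix is a product of $3w$ matrices of height at most $h$ and of $\nu$ matrices of height at most $CLT$. By (H1) and (H3), and since $\|\sigma_b\|\le e^{Ch}$,
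\begin{equation}\label{liouville}
\log\Phi_0\ \ge\ -C\,(Mh+\nu LT)\,.
\end{equation}

A regular segment satisfies $\log\|Y\|\le\log\|g_q\cdots g_1\|+Ch$, and an irregular one satisfies $\log\|Y\|\le CLT$. So~(\ref{chain}) and~(\ref{liouville}) show that, outside an event of probability at most $C/Q$,
$$
\Delta\ \le\ C\,\bigl(Mh+Mhq/R+\nu LT\bigr).
$$
Here $Mhq\le CLn$, and both $q$ and $R$ are at least $Q$. On the exceptional event we use $\Delta\le CLn$. Therefore
$$
n(\lambda_T-\lambda_n)\ =\ \E\Delta\ \le\ CLn/Q\,.
$$
Since $T$ divides $n/2$, we have $\lambda_{n/2}\le\lambda_T$. This proves~(\ref{dyadic}).
\end{proof}

\subsection{Reducible families}

\begin{lemma}\label{blocks}
One can compute a change of basis that makes all matrices of $\cA$ block upper triangular, so that each family of diagonal blocks satisfies {\bf(a)}. Its matrix has entries in a field of bounded degree and has height at most $CL$.
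\end{lemma}
\begin{proof}
The algebra generated by $I$ and $\cA$ has a basis of products of length at most $d^2$. Its radical is the kernel of the form $\tr(ab)$. If the radical is not zero, the ranges of its elements span a nontrivial invariant subspace. If the radical is zero, the family is completely reducible. It then either satisfies {\bf(a)} or commutes with a nonscalar matrix, which is found by solving linear equations. An eigenspace of that matrix is a nontrivial invariant subspace.

By (H2), the subspace found in either case has a basis of height at most $CL$ over an extension of $K$ of degree at most $d$. Complete this basis by coordinate vectors, and repeat the argument for the two diagonal blocks.
\end{proof}

We call the resulting families $\cA^{(1)},\cA^{(2)},\ldots$ the {\em blocks} of $\cA$. There are at most $d$ of them. We write $\lambda^{(j)}$ and $\lambda^{(j)}_k$ for the corresponding quantities~(\ref{LE}). The first formula in the next theorem is well known~\cite{FKi,GMO}; we obtain it along with the rate.

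\begin{theorem}\label{th2}
Let $\cA$ be any family over $K$. If all its blocks are mortal, then $\cA$ is mortal and $\lambda=-\infty$. Otherwise
$$
\lambda\ =\ \max\bigl\{\lambda^{(j)}:\ \cA^{(j)}\text{ is immortal}\bigr\}.
$$
If no block is mortal, then for every $k\ge1$
\begin{equation}\label{rate}
0\ \le\ \lambda_k-\lambda\ \le\ C\,p^{-C}L\,k^{-\alpha},\qquad\alpha=2^{-8d^3}.
\end{equation}
In particular, {\rm(\ref{rate})} holds for every immortal family with no common nontrivial invariant subspace in $K^d$.
\end{theorem}
\begin{proof}
If all blocks are mortal, then some product has only zero diagonal blocks, and so is nilpotent. Otherwise, let $\lambda^*$ be the maximum in the statement. Clearly, $\lambda\ge\lambda^*\ge-CL$.

Let $Y$ be a random product of length $k$, with diagonal blocks $Y^{(j)}$. Put $\xi_j=\max\{0,\log\|Y^{(j)}\|-k\lambda^*\}$. Conjugate the triangular form by a diagonal matrix that multiplies the block in position $(i,j)$ by $e^{-CLk(j-i)}$. For $C$ large enough, the part of $Y$ above the diagonal blocks then has norm at most $e^{k\lambda^*}$. So in the new basis
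$$
\log\|Y\|\ \le\ k\lambda^*+1+\sum_j\xi_j\,.
$$
The change of basis alters norms by a factor of at most $e^{CLk}$. Cutting $X_n$ into pieces of length $k$, we get
\begin{equation}\label{triang}
\lambda_n-\lambda^*\ \le\ \frac1k\Bigl(1+\sum_j\E\xi_j\Bigr)+\frac{CLk}n\,.
\end{equation}

For a mortal block, $\frac1k\E\xi_j\le CL\,\Prob(Y^{(j)}\ne0)$, which tends to zero as $k\to\infty$. For an immortal block, cut $Y^{(j)}$ into pieces of length $k'=\lfloor\sqrt k\rfloor$ and a shorter remainder. The logarithms of the norms of the pieces are independent and are at most $CLk'$ in modulus. Their sum has standard deviation at most $CL\sqrt{kk'}$. Hence
$$
\frac1k\,\E\xi_j\ \le\ \lambda^{(j)}_{k'}-\lambda^{(j)}+CLk^{-1/4}.
$$
Take $k=\lfloor\sqrt n\rfloor$ in~(\ref{triang}) and apply Theorem~\ref{th1} to the immortal blocks. Letting $n\to\infty$ gives $\lambda=\lambda^*$. If no block is mortal, we get~(\ref{rate}) with the exponent $\alpha_0/4\ge\alpha$.

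Finally, suppose $\cA$ is irreducible over $K$. The $K$-algebra generated by $I$ and $\cA$ has a faithful irreducible module, and is therefore simple. Each block defines a nonzero homomorphism of this algebra, which must be injective. So a product that vanishes in one block is itself zero.
\end{proof}

For $K=\Q$ this proves~(\ref{main}).

\begin{remark}
{\em Protasov and Jungers~\cite{PJ} asked for convergent lower bounds for nonnegative matrices with zero rows and columns. For such matrices mortality is decidable from the zero patterns. So~(\ref{rate}) provides these bounds for all nonnegative rational families that are irreducible over $\Q$. For reducible families the blocks may have negative entries, and our method needs to know which of them are mortal.}
\end{remark}

\section{Computing the Lyapunov exponent of general matrices}\label{s5}

In this section the algebraic entries are given exactly, and the probabilities are rational. The maximum of the empty set is $-\infty$.

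\begin{theorem}\label{th3}
There is an algorithm that halts on every family $\cA$ of algebraic matrices and every rational $\varepsilon>0$, and does the following. It finds the blocks $\cA^{(j)}$, which do not depend on $\varepsilon$, and numbers $\mu_j\in\Q\cup\{-\infty\}$ such that, with
$$
\mu\ =\ \max\bigl\{\mu_j:\ \cA^{(j)}\text{ is immortal}\bigr\},
$$
either $\lambda=\mu=-\infty$ or $|\lambda-\mu|\le\varepsilon$.
\end{theorem}
\begin{proof}
Find the blocks by Lemma~\ref{blocks}. For each block, choose $k$ so that the bound of Theorem~\ref{th1} is at most $\varepsilon/2$. This choice uses only the size of the block, the degree, the heights and $p$. List all products of length $k$. If one of them is zero, put $\mu_j=-\infty$. Otherwise, let $\mu_j$ approximate $\lambda^{(j)}_k$ within $\varepsilon/2$. For an immortal block, Theorem~\ref{th1} gives $|\mu_j-\lambda^{(j)}|\le\varepsilon$. It remains to apply Theorem~\ref{th2}.
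\end{proof}

Thus the answers to at most $d$ mortality questions, asked once, allow us to compute $\lambda$ to every accuracy. Without those answers we still obtain a list of at most $d+1$ values, one of which is correct within $\varepsilon$. Conversely, as in~\cite{TB}, approximating $e^\lambda$ decides mortality, because of~(\ref{apriori}). So for algebraic matrices of size at most $d$ the two problems reduce to each other.

Recall that a real number is {\em computable} if some algorithm approximates it to any requested accuracy.

\begin{corollary}\label{c1}
The Lyapunov exponent of every immortal family of algebraic matrices is a computable number. So is every finite exponent of the Lyapunov spectrum.
\end{corollary}
\begin{proof}
For a fixed family, the list of immortal blocks is a finite piece of data and can be built into the algorithm. The sum of the $j$ largest exponents is the largest exponent of the $j$th exterior power of the family.
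\end{proof}

\begin{remark}
{\em Corollary~\ref{c1} extends to products driven by an irreducible finite Markov chain with rational transition probabilities, where state $i$ carries the matrix $A_i$. Choose independently a successor $f(i)$ of every state $i$. Consider the operator on $(\co^d)^m$ that maps the $i$th summand to the $f(i)$th one by $A_i$. Independent products of these operators contain the Markov products started at all states, so they have the same largest exponent. The operators are usually singular, even when the $A_i$ are not.}
\end{remark}

\begin{corollary}\label{c2}
Fix $d$. For immortal rational families that are irreducible over $\Q$, a randomized algorithm finds $\lambda$ within $\varepsilon$ with probability at least $2/3$. Its running time is polynomial in the input length, $1/p$ and $1/\varepsilon$.
\end{corollary}
\begin{proof}
By~(\ref{rate}), we have $\lambda_k-\lambda\le\varepsilon/2$ for some $k$ polynomial in these quantities. A sample of $X_k$ can be computed exactly in polynomial time. By~(\ref{apriori}) and Chebyshev's inequality, the average of $\lceil CL^2\varepsilon^{-2}\rceil$ samples of $\frac1k\log\|X_k\|$ is within $\varepsilon/4$ of $\lambda_k$ with probability at least $3/4$.
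\end{proof}

\begin{corollary}\label{c3}
Let $\cA$ be any immortal family over $K$. Let $\lambda$ and $\lambda'$ be its exponents for two probability vectors with all entries at least $p$, and put $\delta=\sum_j|p_j-p_j'|$. Then $|\lambda-\lambda'|\le Cp^{-C}L\,\delta^{\alpha}$.
\end{corollary}
\begin{proof}
Mortality does not depend on the probabilities, so by Theorem~\ref{th2} it suffices to treat one immortal block. The two laws of $X_k$ are within $k\delta$ in total variation. By~(\ref{apriori}), the two values of $\lambda_k$ differ by at most $CLk\delta$. Apply Theorem~\ref{th1} with $k=\lceil\delta^{-1/2}\rceil$.
\end{proof}

\section{Examples}\label{s6}

\subsection{Immortality of the whole family is not enough}

Let $B_1,\ldots,B_m$ be integer matrices, and let $A_j$ be the direct sum of $2B_j$ and the $1\times1$ matrix $(1)$. The family $\{A_j\}$ is always immortal. Its exponent is $0$ if $\{B_j\}$ is mortal, and is at least $\log2$ otherwise. By~\cite{Pat}, no algorithm approximates $\lambda$ for all immortal integer families. Theorem~\ref{th3} must therefore refer to the blocks.

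\subsection{The rate of convergence}

Consider the example of Kifer~\cite{Kif}, in which $A_1={\rm diag}(2,1/2)$ and $A_2$ exchanges the two coordinates. Here $\log_2\|X_k\|$ is the modulus of the alternating sum of the lengths of the runs of $A_1$ between occurrences of $A_2$. Hence $\lambda=0$, and $\lambda_k$ has order $k^{-1/2}$. For fixed $k$, we have $\lambda_k\to\log2$ as $p_2\to0$. So the constant in~(\ref{rate}) must depend on $p$, and the exponent cannot exceed $1/2$ for $d\ge2$. We do not know whether~(\ref{rate}) holds with $\alpha=1/2$ and a computable constant.

\subsection{A rotation and a projection}

Let $\cA_\omega$ consist of the rotation $A_1$ of the plane by the angle $\pi\omega$ and the orthogonal projection $A_2$ onto the first axis, each with probability $1/2$. For noninteger $\omega$ this family satisfies {\bf(a)}. Protasov and Jungers used $\cA_{1/3}$, which is a limit of mortal families, to rule out continuous lower bounds. Theorem~\ref{th1} applies to this pair. There is no conflict, since our bound is asserted only for immortal families and depends on the degree and the height of the entries.

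The same pairs show that algebraicity is needed. The construction follows the idea used by Braverman and Yampolsky~\cite{BY} for Julia sets.

\begin{theorem}\label{th4}
There is a computable number $\omega$ such that $\cA_\omega$ satisfies {\bf(a)} and {\bf(b)}, and its Lyapunov exponent is finite and not computable.
\end{theorem}
\begin{proof}
We have $A_2A_1^jA_2=\cos(\pi j\omega)A_2$. The norm of a product is the product of the numbers $|\cos\pi j\omega|$ over all occurrences of the patterns $A_2A_1^jA_2$. Such a pattern occurs in $X_n$ on average $\max\{n-j-1,0\}\,2^{-j-2}$ times. By monotone convergence,
$$
-\lambda\ =\ \sum_{j\ge1}\tau_j\,,\qquad \tau_j=-2^{-j-2}\log|\cos\pi j\omega|\ \ge\ 0\,.
$$

Let $k_1,k_2,\ldots$ be a computable enumeration, without repetitions, of an undecidable set of positive integers. Put
$$
n_1=1,\qquad j_s=2^{n_s-1},\qquad n_{s+1}=\lceil2^{j_s-k_s}\rceil+2n_s+4,\qquad\omega=\sum_s2^{-n_s}.
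$$
The number $\omega$ is computable. Its partial sum $\omega_s$ is an odd multiple of $2^{-n_s}$, and $0<\omega-\omega_s\le2^{1-n_{s+1}}$.

Let $j_s\le j<j_{s+1}$. The distance from $j\omega_{s+1}$ to $\frac12+\mathbb Z$ is at least $2^{-n_{s+1}}$, while $j(\omega-\omega_{s+1})\le2^{-n_{s+1}-4}$. Hence $|\cos\pi j\omega|\ge2^{-n_{s+1}}$. In particular, the family is immortal. The sum of $\tau_j$ over this range is at most
$$
2^{-j_s}n_{s+1}\ \le\ 2^{-k_s}+(2n_s+5)\,2^{-j_s},
$$
so $\lambda$ is finite.

On the other hand, $j_s\omega_s\in\frac12+\mathbb Z$, so $|\cos\pi j_s\omega|\le2^{n_s+2-n_{s+1}}$. It follows that $\tau_{j_s}\ge2^{-k_s-2}\log2$.

The numbers $\tau_j$ are computable uniformly in $j$. Suppose $\lambda$ were computable. Given $k$, we could then find $J$ with $\sum_{j>J}\tau_j<2^{-k-2}\log2$. This implies $k_s\ne k$ whenever $j_s>J$. Checking the finitely many remaining $s$ would decide whether $k$ belongs to the set, which is a contradiction.
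\end{proof}

\end{document}
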